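\documentclass[12pt,leqno,twoside]{amsart}
\usepackage{amssymb,amsmath,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bH}{\mathbb H}
\newcommand{\bR}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cV}{\mathcal V}
\newcommand{\cHom}{\mathcal Hom}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\dev}{\operatorname{dev}}

\begin{document}

\title[Hartogs' theorem for meromorphic functions]
{Hartogs' extension theorem for meromorphic functions on cohomologically $(n-1)$-complete complex spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Call $(D,K)$ a \emph{Hartogs pair} in a complex space $X$ if $D\subset X$ is open, $K\subset D$ is compact and $D\setminus K$ is connected. For $X=\bC^n$, $n\geq2$, it is classical that holomorphic and meromorphic functions on $D\setminus K$ extend to $D$. On $(n-1)$-complete manifolds, in the sense of A. Andreotti and H. Grauert \cite{A-G}, this is due to A. Andreotti and C. D. Hill \cite{A-H} for holomorphic functions and to V. Koziarz and F. Sarkis \cite{K-S} for meromorphic ones. J. Merker and E. Porten \cite{M-P} allowed singularities:

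\begin{theorem}\label{MP}
If $(D,K)$ is a Hartogs pair in a connected normal $(n-1)$-complete space of dimension $n\geq 2$, then holomorphic and meromorphic functions on $D\setminus K$ extend to $D$.
\end{theorem}

For holomorphic functions M. Col\c toiu \cite{C} weakened the hypothesis (see also \cite{C-R}, and \cite{R} for a proof without resolution of singularities):

\begin{theorem}\label{Col}
If $(D,K)$ is a Hartogs pair in a connected normal cohomologically $(n-1)$-complete space of dimension $n\geq2$, then holomorphic functions on $D\setminus K$ extend to $D$.
\end{theorem}

The natural common generalization would be that Theorem \ref{Col} holds for meromorphic functions. For $n=2$ it does, since the space is then Stein. We prove it in every dimension for spaces with enough meromorphic functions, and we show that without an additional hypothesis it is false for every $n\geq3$.

Meromorphic functions $f_1,\dots,f_k$ are called \emph{independent} if $df_1\wedge\dots\wedge df_k\not\equiv0$.

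\begin{theorem}\label{main}
Let $X$ be a connected normal cohomologically $(n-1)$-complete space of dimension $n\geq2$, and $(D,K)$ a Hartogs pair in $X$.
\begin{itemize}
\item[(a)] For every reflexive coherent sheaf $\cF$ on $X$, the sections of $\cF$ over $D\setminus K$ extend to $D$.
\item[(b)] Let $f_1,\dots,f_k$ be independent meromorphic functions on $X$. Every meromorphic function $g$ on $D\setminus K$ with $dg\wedge df_1\wedge\dots\wedge df_k\equiv0$ extends meromorphically to $D$.
\item[(c)] If $X$ has $n$ independent meromorphic functions, then every meromorphic function on $D\setminus K$ extends meromorphically to $D$.
\end{itemize}
\end{theorem}

Part (c) is the case $k=n$ of (b). Its extra hypothesis holds for all domains in algebraic varieties, in Moishezon spaces and in Stein spaces, and for all ramified Riemann domains over them. When $D=X$, part (b) characterizes the nonconstant functions which extend: they are those which depend on global meromorphic functions. Part (a) contains Theorem \ref{Col}. It is Ehrenpreis' argument \cite{E} combined with duality, and we claim no novelty for it; compare \cite{B-S}, \cite{V}.

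\begin{theorem}\label{counter}
For every $n\geq3$ there are a connected cohomologically $(n-1)$-complete manifold $X$ of dimension $n$, a compact set $K\subset X$ with $X\setminus K$ connected, and a meromorphic function on $X\setminus K$ which has no meromorphic extension to $X$.
\end{theorem}

By Theorem \ref{MP}, this manifold is not $(n-1)$-complete. So the converse of the Andreotti--Grauert vanishing theorem, recorded as open in \cite{C}, fails. It fails even inside projective manifolds, which shows that Theorem \ref{main}(c) is not covered by Theorem \ref{MP}:

\begin{theorem}\label{domain}
There is a domain $\Omega\subset\bP^3$ with smooth boundary such that, for every $n\geq3$, the manifold $\Omega\times\bP^{n-3}$ is cohomologically $(n-1)$-complete but not $(n-1)$-complete.
\end{theorem}

No smoothly bounded domain in a Stein manifold behaves in this way \cite{E-V}. Counterexamples to the converse have been announced by Y. Alaoui in the preprint \cite{A}: in one version domains in $\bC^n$, in another the complement of the Veronese surface in $\bP^5$. Our construction is of a different kind and does not use those arguments.

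The manifold of Theorem \ref{counter} has $n-3$ independent meromorphic functions. We do not know whether $n-1$ or $n-2$ of them would suffice in Theorem \ref{main}(c).

The proof of (b) is a Cartan--Thullen argument with functions of polynomial growth, as in \cite{J-P}. The examples are twistor spaces \cite{A-H-S}, and they rely on the indefinite Levi form of twistor hypersurfaces \cite{L}. The group theory behind them comes from the fact that a Borel subgroup of $SL_2$ is epimorphic \cite{B-B}, and from a group of G. Baumslag \cite{B}.

\section{Proof of the extension theorem}

All spaces have countable topology. A manifold of dimension $n$ is $q$-complete if it has a smooth exhaustion function whose Levi form has at least $n-q+1$ positive eigenvalues everywhere; see \cite{A-G} for singular spaces. A space $X$ is cohomologically $q$-complete if $H^i(X,\cF)=0$ for all $i\geq q$ and all coherent $\cF$.

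Let $\mathbf K_X$ be the dualizing complex of an $n$-dimensional space $X$. Its lowest nonzero cohomology sheaf is $\omega_X=\mathcal H^{-n}(\mathbf K_X)$, which is reflexive of rank one if $X$ is normal. If $X$ is smooth, $\omega_X$ is the canonical sheaf and $\mathbf K_X\simeq\omega_X[n]$. We use the following case of the duality theorem of J.-P. Ramis and G. Ruget \cite{R-R} (see also \cite[Ch. VII]{B-S}).

\begin{theorem}\label{dual}
Let $\cF$ be coherent on $X$ and $H^{i+1}(X,\cF)=0$. Then the trace pairing identifies $\Ext_c^{-i}(X;\cF,\mathbf K_X)$ with the space of continuous linear forms on $H^i(X,\cF)$. Under this pairing, restriction to an open subset is transposed to extension by zero.
\end{theorem}

In the rest of this section $X,D,K$ are as in Theorem \ref{main}, with $K\ne\emptyset$. If $Y\subset X$ is a compact irreducible analytic set of dimension $d$, then $H^d(Y,\omega_Y)$ is dual to $\Hom(\omega_Y,\omega_Y)\neq0$, so $d\leq n-2$. Thus $X$ is not compact and contains no compact hypersurface. Every component of $D$, and every component of $X\setminus K$, meets $D\setminus K$. Hence $D$ and $X\setminus K$ are connected.

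\begin{lemma}\label{H1c}
$H^1_c(X,\cF)=0$ for every reflexive coherent sheaf $\cF$ on $X$.
\end{lemma}

\begin{proof}
Put $\cG=\cHom(\cF,\omega_X)$. The natural map $\cF\to\cHom(\cG,\omega_X)$ is a map of reflexive sheaves and is bijective outside a set of codimension $\geq2$, so it is bijective. Therefore $R\cHom(\cG,\mathbf K_X)$ has no cohomology in degrees $<-n$, and its cohomology in degree $-n$ is $\cF$. The hypercohomology spectral sequence embeds $H^1_c(X,\cF)$ into $\Ext_c^{1-n}(X;\cG,\mathbf K_X)$. This group vanishes by Theorem \ref{dual}, because $H^{n-1}(X,\cG)=H^n(X,\cG)=0$.
\end{proof}

Let $L$ be a compact subset of an open set $D'$, let $\cF$ be reflexive and $s\in\cF(D'\setminus L)$. Viewed as a cocycle of the covering $\{D',X\setminus L\}$, $s$ defines a class in $H^1_c(X,\cF)$. By Lemma \ref{H1c},
\begin{equation}\label{split}
s=s_1-s_2,\qquad s_1\in\cF(D'),\quad s_2\in\cF(X\setminus L),
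\end{equation}
where $s_2$ vanishes outside a compact subset of $X$. For $D'=D$ and $L=K$ the identity theorem gives $s_2=0$. This proves Theorem \ref{main}(a).

\begin{lemma}\label{poles}
Let $S\subset X$ be a nowhere dense analytic set. A meromorphic function $s$ on $D\setminus K$ which is holomorphic outside $S$ extends to a meromorphic function on $D$ which is holomorphic outside $S$.
\end{lemma}

\begin{proof}
Choose a compact neighborhood $L$ of $K$ and an open set $D'$ with $L\subset D'\Subset D$. Let $\mathcal I$ be the ideal sheaf of $S$. Since $D'\setminus L\Subset D\setminus K$, the Nullstellensatz shows that on $D'\setminus L$ the function $s$ is a section of the reflexive sheaf $\cHom(\mathcal I^m,\cO_X)$ for some $m$. Apply \eqref{split}. The formula $s_2=s_1-s$ on $D'\setminus K$ continues $s_2$ meromorphically to the connected space $X\setminus K$. Hence $s_2=0$, and $s_1$ gives the extension.
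\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(b)]
Put $\varphi=(f_1,\dots,f_k)$. Let $S$ be the nowhere dense analytic set of points where $X$ is singular, or $\varphi$ is not holomorphic, or $\varphi$ has rank $<k$. The manifolds $D^\circ=D\setminus S$ and $U=D^\circ\setminus K$ are connected, since $X$ is normal.

\smallskip
\emph{Step 1: a Riemann domain.} For $x\in U$ there is a unique meromorphic germ $g_x$ at $\varphi(x)\in\bC^k$ with $g=g_x\circ\varphi$ near $x$. Let $p:R\to\bC^k$ be the connected component of the sheaf of meromorphic germs on $\bC^k$ which contains the $g_x$, and let $G$ be the tautological meromorphic function on $R$. The map $\iota:U\to R$, $x\mapsto g_x$, is holomorphic, and
\[
p\circ\iota=\varphi,\qquad G\circ\iota=g .
\]
By Levi's extension theorem $R$ is pseudoconvex, and by Oka's theorem it is Stein (see \cite{J-P}). Let $\delta$ be the minimum of $1$ and the Euclidean boundary distance of $R$. Then $-\log\delta$ is plurisubharmonic. On the univalent ball $B_y$ of center $y$ and radius $\delta(y)/2$ we have $\delta(y)/2\leq\delta\leq3\delta(y)/2$.

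Let $\mathcal A$ be the Hilbert space of all $h\in\cO(R)$ with
\[
\|h\|^2=\int_R|h|^2\,\delta^4\,(1+|p|^2)^{-k-2}\,d\lambda<\infty ,
\]
where $d\lambda$ is the Euclidean volume. The mean value inequality on $B_y$ gives
\begin{equation}\label{growth}
|h(y)|\leq C\|h\|\,\delta(y)^{-k-2}(1+|p(y)|)^{k+2}.
\end{equation}

\smallskip
\emph{Step 2: for every $y\in R$ there is $h_y\in\mathcal A$ which equals $1$ at $y$, vanishes at all other points over $p(y)$, and satisfies}
\begin{equation}\label{peak}
\|h_y\|\leq C(1+|p(y)|)^k\,\delta(y),
\end{equation}
\emph{with $C$ independent of $y$.}

Take a cut-off function $0\le\chi\le1$ supported in $B_y$, equal to $1$ on the concentric ball of half the radius, with $|\bar\partial\chi|\leq C/\delta(y)$. The weight $\psi=-4\log\delta+2k\log|p-p(y)|$ is plurisubharmonic. H\"ormander's theorem (\cite[Theorem 4.4.2]{Ho}; for Stein Riemann domains see \cite{D}) gives $\eta$ with $\bar\partial\eta=\bar\partial\chi$ and
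\[
\int_R|\eta|^2e^{-\psi}(1+|p|^2)^{-2}d\lambda\leq C\int_R|\bar\partial\chi|^2e^{-\psi}d\lambda\leq C'\delta(y)^2 .
\]
Near the points over $p(y)$ the function $\eta$ is holomorphic and $e^{-\psi}$ is not integrable, so $\eta$ vanishes at these points. Put $h_y=\chi-\eta$. Then \eqref{peak} follows from $\|\chi\|\leq C\delta(y)$ and $|p-p(y)|^2\leq(1+|p|^2)(1+|p(y)|^2)$.

\smallskip
\emph{Step 3: for $h\in\mathcal A$ the function $h\circ\iota$ extends to some $\tilde h\in\cO(D^\circ)$.}

Work in coordinates near a smooth point $x_0$ of $D\setminus K$. Let $J\not\equiv0$ be a $k\times k$ minor of the Jacobian matrix of $\varphi$. Choose a holomorphic function $\sigma\not\equiv0$ such that all $\sigma f_i$ and $\sigma/J$ are holomorphic. Then $S\subset\{\sigma=0\}$ near $x_0$. Let $x$ be close to $x_0$, with $\epsilon=|\sigma(x)|>0$. On a ball of radius $c\epsilon$ about $x$ we have $|\sigma|\geq\epsilon/2$, and the derivatives of $\varphi$ of order $\leq2$ are $O(\epsilon^{-3})$. Also $|J(x)|\geq c\epsilon$.

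By the inverse function theorem with bounds, $\varphi$ has a holomorphic section through $x$, with values in $U$, over the ball of radius $c'\epsilon^m$ about $\varphi(x)$. Here $c,c',m$ do not depend on $x$. Composing the section with $\iota$, we get $\delta(\iota(x))\geq c'\epsilon^m$. By \eqref{growth}, $h\circ\iota$ is bounded by a constant times a negative power of $|\sigma|$, so it is meromorphic near $x_0$.

On a normal space, meromorphic functions extend across analytic sets of codimension $\geq2$ \cite[Ch. 9]{G-R}. So $h\circ\iota$ is meromorphic on $D\setminus K$, and Lemma \ref{poles} gives $\tilde h$. By the identity theorem the linear map $\mathcal A\to\cO(D^\circ)$, $h\mapsto\tilde h$, has closed graph. It is therefore continuous.

\smallskip
\emph{Step 4: $\iota$ extends to $D^\circ$.}

Fix $x_1\in U$ and a path $\gamma:[0,1]\to D^\circ$ starting at $x_1$. Let $\hat\gamma$ be the maximal lift of $\varphi\circ\gamma$ to $R$ starting at $\iota(x_1)$. Along $\hat\gamma$ the local inverses of $p$, composed with $\varphi$, continue $\iota$ analytically. Hence
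\begin{equation}\label{cont}
h(\hat\gamma(t))=\tilde h(\gamma(t))\qquad\text{for all }h\in\mathcal A .
\end{equation}
Take $h=h_y$ with $y=\hat\gamma(t)$. Step 3 and \eqref{peak} give $1\leq C_\gamma\|h_y\|\leq C'_\gamma\,\delta(\hat\gamma(t))$, with constants independent of $t$. So $\delta$ is bounded below along $\hat\gamma$, and the lift exists on all of $[0,1]$.

By \eqref{cont} and Step 2, the point $\hat\gamma(1)$ depends only on $\gamma(1)$. Thus $\iota$ extends to a holomorphic submersion $D^\circ\to R$, and $G\circ\iota$ extends $g$ to $D^\circ$.

\smallskip
\emph{Step 5: extension across $S\cap K$.}

Now $g$ is meromorphic on $D\setminus(S\cap K)$. Let $A$ be an $(n-1)$-dimensional irreducible component of $S\cap D$. It is not compact, so it meets $D\setminus K$. The points of $A$ at which $X$ and $S$ are smooth form a connected dense submanifold of $A$. In it, the set of points across which $g$ extends is open and nonempty. It is also closed, by Levi's theorem for Hartogs figures. Hence $g$ is meromorphic outside an analytic subset of $D$ of codimension $\geq2$, and therefore on $D$.
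\end{proof}

\section{A vanishing theorem for twistor spaces}

Identify $\bC^4$ with $\bH^2$, scalars acting on the right, and write $q_1=z_1+jz_2$, $q_2=z_3+jz_4$. The fibers of the map
\[
\pi:\bP^3\to\bH\bP^1=S^4,\qquad [q_1:q_2]\mapsto q_1q_2^{-1},
\]
are projective lines. The group $SL_2(\bH)$ acts on the left on both spaces, holomorphically on $\bP^3$, and $\pi$ is equivariant. The preimage of a round sphere in $\bH$ is a real quadric $|q_1-x_0q_2|^2=r^2|q_2|^2$, given by a Hermitian form of signature $(2,2)$. Its Levi form has one positive and one negative eigenvalue at each point.

Let $N$ be a connected real $4$-manifold with universal covering $\tilde N$. A \emph{flat structure} on $N$ consists of a homomorphism $\rho:\pi_1(N)\to SL_2(\bH)$ and a $\rho$-equivariant local diffeomorphism $\dev:\tilde N\to S^4$. Its twistor space is the complex threefold
\[
Z(N)=\tilde Z/\pi_1(N),\qquad \tilde Z=\{(y,z)\in\tilde N\times\bP^3:\ \dev(y)=\pi(z)\},
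\]
where the complex structure is pulled back from $\bP^3$. The projection $Z(N)\to N$ is again denoted by $\pi$. It is proper, and locally over $N$ it is isomorphic to $\bP^3\to S^4$. We write $\omega$ for the canonical sheaf.

\begin{lemma}\label{balls}
Let $B'\Subset B$ be Euclidean balls in $\bH$, and let $\cF$ be coherent on $\pi^{-1}B$.
\begin{itemize}
\item[(i)] The restriction $\Hom(\pi^{-1}B;\cF,\omega)\to\Hom(\pi^{-1}B';\cF,\omega)$ is bijective, and these spaces are finite dimensional.
\item[(ii)] The restriction $\Ext^1(\pi^{-1}B;\cF,\omega)\to\Ext^1(\pi^{-1}B';\cF,\omega)$ is injective.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The sheaf $\cHom(\cF,\omega)$ is locally the kernel of a map between free sheaves. So its sections satisfy the identity theorem, which gives injectivity. For the same reason they extend, as holomorphic functions do, across any boundary point at which the Levi form has a negative eigenvalue.

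Join $B_0=B'$ to $B_1=B$ by the increasing family of balls $B_t$ whose centers and radii are affine in $t$. For a given section there is a largest $t$ such that it extends to $\pi^{-1}B_t$. If $t<1$, it extends locally across every point of the compact boundary of $\pi^{-1}B_t$. These local extensions glue in a collar by the identity theorem, which contradicts the choice of $t$. So the restriction is bijective. It is also a compact operator between Fr\'echet spaces, so the dimension is finite.

(ii) A class is represented by an exact sequence $0\to\omega\to\cG\to\cF\to0$, with $\cG$ coherent. If the class vanishes over $B'$, there is a retraction $\cG\to\omega$ on $\pi^{-1}B'$. By (i), applied to $\cG$, it extends to $\pi^{-1}B$. The extension is a retraction by the identity theorem.
\end{proof}

\begin{proposition}\label{vanish}
Let $N$ have a flat structure. Suppose that $N$ is exhausted by compact connected $4$-manifolds $M_0\subset M_1\subset\cdots$ with smooth connected boundaries, where $M_{j+1}$ is obtained from $M_j$ by adding a collar and finitely many handles of index $1$ and $2$. Suppose also that
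\[
H^1(M_0,\partial M_0;\cV)=0
\]
for every local system $\cV$ of finite dimensional complex vector spaces on $N$. Then $Z(N)\times\bP^{n-3}$ is cohomologically $(n-1)$-complete for every $n\geq3$.
\end{proposition}

\begin{proof}
Let $N_j$ be the interior of $M_j$. Put $T_j=N_{j+1}\setminus N_j$, $X=Z(N)$ and $X_j=\pi^{-1}N_j$. Fix a coherent sheaf $\cF$ on $X$. Connected noncompact threefolds are $3$-complete \cite{G-W}, so by \cite{A-G} the cohomology of $\cF$ on $X$ and on $X_j$ vanishes in degrees $\geq3$. We show that $H^2(X,\cF)=0$.

Let $\mathcal C=R\cHom(\cF,\omega)$. For a locally closed set $T\subset N$, write $E^i(T)$ for the $i$-th hypercohomology group with compact supports of $\mathcal C$ on $\pi^{-1}T$. Thus $E^i(N_j)=\Ext^i_c(X_j;\cF,\omega)$. We claim that
\begin{equation}\label{E1}
E^1(N_j)=0\quad\text{and}\quad E^1(T_j)=0 .
\end{equation}
Since $\pi$ is proper, the Leray spectral sequence gives an exact sequence
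\[
H^1_c(T,\cV)\to E^1(T)\to H^0_c(T,R^1\pi_*\mathcal C),\qquad \cV=\pi_*\cHom(\cF,\omega).
\]
The sheaf $R^1\pi_*\mathcal C$ is associated with the presheaf $W\mapsto\Ext^1(\pi^{-1}W;\cF,\omega)$. By Lemma \ref{balls}(ii), the support of any of its sections over $T$ is open and closed in $T$. The sets $N_j$ and $T_j$ are connected and noncompact, so for them the right-hand term vanishes.

By Lemma \ref{balls}(i), $\cV$ is a local system of finite rank on $N$. The cobordism $M_{j+1}\setminus N_j$ is built on $\partial M_{j+1}$ with handles of index $2$ and $3$. Hence
\[
H^1_c(T_j,\cV)=H^1(M_{j+1}\setminus N_j,\partial M_{j+1};\cV)=0 .
\]
By hypothesis $H^1_c(N_0,\cV)=0$. The exact sequences $H^1_c(N_j,\cV)\to H^1_c(N_{j+1},\cV)\to H^1_c(T_j,\cV)$ now give $H^1_c(N_j,\cV)=0$ for all $j$. This proves \eqref{E1}.

Next we show that $H^2(X_j,\cF)=0$. At each point of $\partial N_j$ there is, in a chart of the flat structure, a small ball touching $N_j$ from outside. So the Levi form of $\partial X_j$ dominates that of one of the quadrics above, and it has a positive eigenvalue. If $r$ is a defining function of $X_j$ and $A$ is large, then $-\log(1-e^{Ar})$ is an exhaustion function whose Levi form has two positive eigenvalues outside a compact set. By the finiteness theorem \cite[Th\'eor\`eme 14]{A-G}, $H^2(X_j,\cF)$ is finite dimensional, hence Hausdorff. By Theorem \ref{dual} its dual is $E^1(N_j)=0$, so it vanishes.

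Theorem \ref{dual} now identifies $E^2(N_j)$ with the dual of $H^1(X_j,\cF)$. The exact sequence
\[
0=E^1(T_j)\to E^2(N_j)\to E^2(N_{j+1})
\]
and the Hahn--Banach theorem show that $H^1(X_{j+1},\cF)\to H^1(X_j,\cF)$ has dense image.

We pass to the limit by the Mittag-Leffler argument of \cite{A-G}. Let $\mathfrak U$ be a countable base of relatively compact Stein open subsets of $X$, and let $\mathfrak U_j$ consist of those contained in $X_j$. Cochains of $\mathfrak U_j$ extend by zero, so the $1$-cocycles of $\mathfrak U_{j+1}$ restrict to a dense subspace of the $1$-cocycles of $\mathfrak U_j$. A $2$-cocycle of $\mathfrak U$ is the coboundary of a cochain $b_j$ on each $\mathfrak U_j$. Correcting the $b_j$ successively by $1$-cocycles, we make them converge on every $\mathfrak U_i$. Thus $H^2(X,\cF)=0$, and $X$ is cohomologically $2$-complete.

Finally, the direct images on $X$ of a coherent sheaf on $X\times\bP^{n-3}$ are coherent by Grauert's theorem, and they vanish in degrees $>n-3$. The Leray spectral sequence gives the assertion for every $n$.
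\end{proof}

The hypothesis on $M_0$ will be checked as follows.

\begin{lemma}\label{fixed}
Let $M$ be a compact connected manifold with connected boundary. Let $\Gamma=\pi_1(M)$, and let $\Gamma_0$ be the image of $\pi_1(\partial M)$ in $\Gamma$. Let $\cV$ be the local system of a representation of $\Gamma$ on $V$. Suppose that, for every affine action of $\Gamma$ on $V$ with this linear part, all fixed points of $\Gamma_0$ are fixed by $\Gamma$. Then $H^1(M,\partial M;\cV)=0$.
\end{lemma}

\begin{proof}
The hypothesis for the linear action itself says that $H^0(M,\cV)\to H^0(\partial M,\cV)$ is onto. A class in $H^1(M,\cV)$ is given by an affine action. It vanishes on $\partial M$ if and only if $\Gamma_0$ has a fixed point, and on $M$ if and only if $\Gamma$ has one. So $H^1(M,\cV)\to H^1(\partial M,\cV)$ is injective. The exact sequence of the pair finishes the proof.
\end{proof}

Recall that an affine action on $V$ is induced by a linear action on $V\oplus\bC$.

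\section{Construction of the examples}

Let $\Gamma$ be the group with generators $a,u,w$ and relations
\begin{equation}\label{rel}
aua^{-1}=u^4,\qquad waw^{-1}=a^{-1},\qquad w=u\,(wuw^{-1})\,u .
\end{equation}
Let $\Gamma_\infty$ be obtained from $\Gamma$ by adding generators $t_k$, $k\geq1$, and relations
\begin{equation}\label{roots}
t_k^{\,k}=u,\qquad at_ka^{-1}=t_k^{\,4}.
\end{equation}
A direct computation shows that a homomorphism $\rho:\Gamma_\infty\to SL_2(\bR)\subset SL_2(\bH)$ is defined by
\[
a\mapsto\begin{pmatrix}2&0\\0&\frac12\end{pmatrix},\quad
u\mapsto\begin{pmatrix}1&1\\0&1\end{pmatrix},\quad
w\mapsto\begin{pmatrix}0&1\\-1&0\end{pmatrix},\quad
t_k\mapsto\begin{pmatrix}1&\frac1k\\0&1\end{pmatrix}.
\]

\begin{lemma}\label{group}
{\rm(i)} In every finite dimensional complex representation of $\Gamma_\infty$, the element $u$ is unipotent.

{\rm(ii)} In a finite dimensional complex representation of $\Gamma$ in which $u$ is unipotent, every vector fixed by $a$ and $u$ is fixed by $\Gamma$.
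\end{lemma}

\begin{proof}
(i) Let $d$ be the dimension. By \eqref{roots}, the map $\lambda\mapsto\lambda^4$ permutes the eigenvalues of $t_k$. So they all satisfy $\lambda^{4^{d!}}=\lambda$. For $k=4^{d!}-1$ it follows that all eigenvalues of $u=t_k^{\,k}$ are equal to $1$.

(ii) Put $v=wuw^{-1}$, and let $E=\log u$ and $F=\log v$ be the nilpotent logarithms. By \eqref{rel}, $aEa^{-1}=4E$ and $aFa^{-1}=F/4$. Let $x$ be fixed by $a$ and $u$. Then $y=wx$ is fixed by $a$, and $y=uvux=uvx$. So $u^{-1}y=vx$, that is,
\[
\sum_{i\geq0}\frac{(-E)^iy}{i!}=\sum_{i\geq0}\frac{F^ix}{i!}.
\]
The element $a$ multiplies the $i$-th term on the left by $4^i$, and the $i$-th term on the right by $4^{-i}$. Comparing the components of eigenvalue $1$, we get $y=x$.
\end{proof}

We also need the following theorem of M. Gromov \cite{G} and A. Phillips \cite{P}.

\begin{theorem}\label{GP}
Let $N$ be a connected noncompact manifold without boundary, $Q$ a foliated manifold with normal bundle $\nu$, and $s:N\to Q$ a continuous map. If there is a bundle epimorphism $TN\to s^*\nu$, then $s$ is homotopic to a smooth map transverse to the foliation.
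\end{theorem}

\begin{proof}[Proof of Theorem \ref{counter}]
\emph{The $4$-manifold.} Take a closed spin $4$-manifold with fundamental group $\Gamma$, for instance the boundary of a regular neighborhood in $\bR^5$ of a presentation complex. Remove an open regular neighborhood of an embedded wedge of two circles representing $a$ and $u$, and call the result $M_0$. By general position $\pi_1(M_0)=\Gamma$. The boundary $\partial M_0$ is connected, and $\pi_1(\partial M_0)$ is free on $a,u$.

We construct $M_k$ from $M_{k-1}$. First add a collar and an orientable $1$-handle, which gives a new generator $t_k$. Then add two $2$-handles which realize the relations \eqref{roots} in the fundamental group of the part outside $\operatorname{int}M_0$. This is possible because that part is built on its outer boundary with handles of index $\geq2$, so each of its loops is homotopic in it to a loop in the outer boundary. Choose the framings so that the spin structure extends.

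All the boundaries $\partial M_k$ are connected. The union $N=\bigcup M_k$ is an open spin manifold with $\pi_1(N)=\Gamma_\infty$. The set $N\setminus M_0$ is connected, and its fundamental group is generated by $a$, $u$ and the $t_k$.

\smallskip
\emph{The flat structure.} The manifold $N$ has the homotopy type of a complex of dimension $\leq3$. The groups $\operatorname{Spin}(4)$ and $SL_2(\bH)$ are $2$-connected, the second because it retracts onto $Sp(2)$. So $TN$ is trivial, and so is the principal $SL_2(\bH)$-bundle defined by $\rho$.

Hence the flat bundle $Q=(\tilde N\times S^4)/\Gamma_\infty$ has a section $s$ along which its vertical tangent bundle is trivial. The vertical tangent bundle is the normal bundle of the foliation of $Q$ by the images of the sets $\tilde N\times\{x\}$. By Theorem \ref{GP}, $s$ is homotopic to a map transverse to this foliation. Lifting the homotopy, we get an equivariant map $\tilde N\to\tilde N\times S^4$. Its second component is a $\rho$-equivariant local diffeomorphism $\dev:\tilde N\to S^4$.

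\smallskip
\emph{The cohomology.} Let $V$ be a finite dimensional representation of $\Gamma_\infty$. By Lemma \ref{group}(i), $u$ is unipotent on $V$. So $u$ is also unipotent on $V\oplus\bC$, for every affine action of $\Gamma$ with linear part $V$. Lemma \ref{group}(ii) and Lemma \ref{fixed} give $H^1(M_0,\partial M_0;\cV)=0$. By Proposition \ref{vanish}, $X=Z(N)\times\bP^{n-3}$ is cohomologically $(n-1)$-complete.

\smallskip
\emph{The function.} The set $K=\pi^{-1}(M_0)\times\bP^{n-3}$ is compact and has connected complement. Let $\tilde g$ be the pull-back of the rational function $z_3/z_4$ from $\bP^3$ to the connected covering $\tilde Z\times\bP^{n-3}$ of $X$. A real upper triangular matrix multiplies $q_2$ by a real number. So $\tilde g$ is invariant under the subgroup generated by $a$, $u$ and the $t_k$. This subgroup is the stabilizer of a component $W$ of the preimage of $X\setminus K$. Therefore $\tilde g|_W$ descends to a meromorphic function $g$ on $X\setminus K$.

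Suppose that $g$ extends to $X$. The lift of the extension agrees with $\tilde g$ on $W$, hence everywhere. So $\tilde g$ is invariant under $w$. This is false, because $\rho(w)$ transforms $z_3/z_4$ into $z_1/z_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{domain}]
\emph{The group.} Consider Baumslag's group \cite{B}
\[
\Lambda=\langle a,t\mid bab^{-1}=a^2\rangle,\qquad b=tat^{-1}.
\]
It is an HNN extension of $\langle a,b\mid bab^{-1}=a^2\rangle$, so $a\neq1$. Since $a$ is a commutator, $\Lambda\neq\langle t\rangle$.

In a finite quotient of $\Lambda$, the elements $a$ and $b$ have the same order $m$, so $m$ divides $2^m-1$. If $\ell$ were the least prime factor of $m$, the order of $2$ modulo $\ell$ would divide both $m$ and $\ell-1$, which is impossible. Thus $m=1$. Finitely generated linear groups are residually finite \cite{Ma}, so $a$ acts trivially in every finite dimensional complex representation of $\Lambda$. In such a representation every vector fixed by $t$ is therefore fixed by $\Lambda$.

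\smallskip
\emph{The domain.} We realize $\Lambda$ as a knot group by Kervaire's method \cite{K}. Let $P$ be an orientable $5$-dimensional handlebody with one $0$-handle, two $1$-handles $a,t$, and one $2$-handle attached along the relator. Then $\pi_1(\partial P)=\Lambda$. Attach a further $2$-handle along a circle $c\subset\partial P$ which runs once over the handle $t$ and cancels it.

What remains is $S^1\times B^4$ with a $2$-handle attached along a circle homotopic to $a^{-1}$. Homotopic circles in a $4$-manifold are isotopic, so this handle cancels too, and the result is $B^5$. Hence the complement $M$ of an open tubular neighborhood of $c$ in $\partial P$ embeds in $S^4$. We have $\pi_1(M)=\Lambda$ and $\partial M=S^1\times S^2$, and $\pi_1(\partial M)$ is generated by $t$.

Let $N=\operatorname{int}M\subset S^4$, with the induced flat structure. Then $\Omega=Z(N)=\pi^{-1}(N)$ is a smoothly bounded domain in $\bP^3$. Exhaust $N$ by the complements $M_j$ of thinner and thinner open collars of $\partial M$. By Lemma \ref{fixed} and Proposition \ref{vanish}, $X=\Omega\times\bP^{n-3}$ is cohomologically $(n-1)$-complete.

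\smallskip
\emph{$X$ is not $(n-1)$-complete.} Suppose it is. Then it has a Morse exhaustion function whose Levi form has at least two positive eigenvalues everywhere. All critical points of such a function have index $\leq2n-2$. By Poincar\'e duality,
\[
H^1_c(X,\mathcal W)=H_{2n-1}(X,\mathcal W)=0
\]
for every local system $\mathcal W$, of any rank. So every section of $\mathcal W$ near infinity agrees, outside a compact set, with a global section.

Take the local system of the infinite dimensional representation $\bC[\Lambda/\langle t\rangle]$ of $\pi_1(X)=\Lambda$. The basis vector of the trivial coset is fixed by $t$, so it defines a section over the part of $X$ lying above $N\setminus M_0$. This vector is not fixed by $\Lambda$, a contradiction.
\end{proof}

\end{document}
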